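\documentclass[a4paper]{article}

\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\begin{center}
\LARGE
\textbf{Curves with many points in $\PG(2,q)$ and the second largest complete arc}
\bigskip\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{minipage}{110mm}
\small
\textbf{Abstract.} We prove that, for all large $q$, the second largest complete arc in $\PG(2,q)$ has at most $q-\sqrt{q}+1$ points, with equality exactly when $q$ is a square. For non-square $q$ we pass the square-root barrier: if $r$ is the order of the largest proper subfield of $\F_{q}$, the arc has at most $q-q^{1-o(1)}/r$ points, and the MDS conjecture holds in dimension up to $q^{1-o(1)}/r$. The proofs rest on a lacunary equation satisfied by plane curves with many rational points.
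\medskip

\textbf{Keywords.} Arcs, finite plane, lacunary polynomials, MDS conjecture.
\medskip

\textbf{MSC2020.} 51E21, 11G20, 11T06, 94B05.
\end{minipage}
\bigskip

\section{Introduction}

Few problems in finite geometry are as old as that of describing the large \textit{arcs} of $\PG(2,q)$, the sets of points of which no three are collinear. For $q$ odd the largest arcs have $q+1$ points and, by Segre's theorem, are conics; for $q$ even they have $q+2$ points and are called hyperovals. An arc is \textit{complete} if no larger arc contains it, and the next question, raised by Segre, is to find the size $m'(2,q)$ of the second largest complete arc.

Much of the interest of this number comes from coding theory. An arc in $\PG(k-1,q)$ is a set of points of which no $k$ lie in a hyperplane, and it is the same object as a linear MDS code of dimension $k$. The MDS conjecture predicts that for $4\leq k\leq q-2$ an arc has at most $q+1$ points. Ball \cite{Bal12} proved it for $k\leq p$, where $p$ is the characteristic, and hence for $q$ prime; this was extended to $k\leq 2p-2$ in \cite{BDB12}. For general $q$, what is known in large dimension comes from plane curves and plane arcs, and it stops at $k$ of order $\sqrt{q}$ or $\sqrt{pq}$. We refer to \cite{BL19} for a survey.

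For $q$ square there is a reason for the square root, since complete arcs with $q-\sqrt{q}+1$ points exist as soon as $q\geq 9$ \cite{Kes81} \cite{FHT86} \cite{BS86}. A conjecture going back to these examples says that $m'(2,q)=q-\sqrt{q}+1$ for every square $q>9$; it is known for $q$ even. For $q$ non-square no comparable example has been found, and yet in fixed characteristic the upper bounds have kept the same order. Here we prove the conjecture for all large $q$, and we show that the square root is special to fields with a subfield of index two.

\begin{center}
***
\end{center}

We write $q=p^{e}$ with $p$ prime, and we call $r$ the order of the largest proper subfield of $\F_{q}$, with $r=1$ if $e=1$. The algebraic closure of $\F_{q}$ is $\Fb$; irreducibility and components are understood over $\Fb$, and ``rational'' means defined over $\F_{q}$. All constants implied by $O$, $\ll$, $\gg$ are absolute.

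To our knowledge, the strongest bounds available for large $q$ are the following (see also \cite{HK96}, which has a better constant than (b) for some small $p$).

\begin{theorem}\label{th:known}
Let $q>9$.
\begin{enumerate}[(a)]
\item \cite{Seg67} If $q$ is even, $m'(2,q)\leq q-\sqrt{q}+1$.
\item \cite{Vol90} \cite{Vol91} If $e=1$, $m'(2,q)\leq\frac{44}{45}q+\frac{8}{9}$. If $e\geq 3$ is odd, $m'(2,q)\leq q-\frac{1}{4}\sqrt{pq}+\frac{29}{16}p+1$ for $p$ odd and $m'(2,q)\leq q-\sqrt{2q}+2$ for $p=2$.
\item \cite{BL18} If $q$ is an odd square, $m'(2,q)<q-\sqrt{q}+\frac{\sqrt{q}}{p}+3$.
\end{enumerate}
\end{theorem}

Our plan has a parallel in a different problem. In Dona's treatment \cite{Don19} of the directions determined by at most $q$ points, which follows R\'edei, Sz\H{o}nyi and Fancsali-Sziklai-Tak\'ats, the estimate is governed by a power $p^{j}$ attached to a lacunary polynomial, and a second, independent argument is used to control that power. It is remarked there that one would like to know $j\mid e$, and a counting argument giving $p^{j}\leq\sqrt{q}$ serves as a substitute. We take two similar steps for the tangents of an arc. They lie on a plane curve with many rational points; we find a lacunary polynomial vanishing on this curve, and then we tie its exponent to a subfield. The theorems of Kneser and Ruzsa, which enter \cite{Don19} as statements on growth in groups, are used here in their versions for subspaces of a field.

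Fix a large enough absolute constant $c$, and set
\begin{equation*}
\tau(q)=\frac{q}{r}\cdot c^{-\min\{e,\sqrt{\log q}\}}.
\end{equation*}
We take $c$ so large that $\tau(q)\leq 10^{-4}q$. The statement about curves is the following.

\begin{theorem}\label{th:curves}
Let $\cC$ be an irreducible plane curve of degree $d\geq 3$ defined over $\F_{q}$, possibly singular, with at least $0.45\,dq$ rational points. Then $d>2\tau(q)$.
\end{theorem}

The factor $q/r$ is optimal: for $r\geq 3$, the Fermat curve of degree $d=\frac{q-1}{r-1}$ has $d(q-d+2)$ rational points. Our first main result on arcs is a consequence.

\begin{theorem}\label{th:arcs}
Let $q$ be a prime power.
\begin{enumerate}[(a)]
\item\label{th:arcsplane} Every arc in $\PG(2,q)$ with at least $q+2-\tau(q)$ points lies in a conic if $q$ is odd, and in a hyperoval if $q$ is even.
\item\label{th:arcsmds} If $4\leq k\leq\tau(q)$, every arc in $\PG(k-1,q)$ has at most $q+1$ points.
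\end{enumerate}
\end{theorem}

We have $\tau(q)\geq q^{2/3-o(1)}$ for all non-squares, and $\tau(q)=q^{1-o(1)}$ when $e$ is a large prime; for $q=2^{e}$ the earlier range had order $\sqrt{q}$. For $e=1,3$ we recover the order of magnitude of Theorem~\ref{th:known}(b), and for every odd $e\geq 5$ we gain a power of $q$.

When $q$ is a square Theorem~\ref{th:arcs} says nothing new. The lacunary polynomial, however, then has bounded complexity, and this leads to our second main result.

\begin{theorem}\label{th:square}
There is an absolute constant $q_{0}$ such that $m'(2,q)\leq q-\sqrt{q}+1$ for every prime power $q\geq q_{0}$, with equality if and only if $q$ is a square.
\end{theorem}

Let us say what is left open. We have not computed $c$ or $q_{0}$, so the conjecture for squares remains undecided for finitely many $q$. We do not know the true order of $q-m'(2,q)$ for non-squares, and we do not prove the MDS conjecture in full.

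\section{Curves with many points in $\PG(2,q)$}

In this section $\cC$ is as in Theorem~\ref{th:curves}. We put $\delta=d/q$ and suppose $\delta\leq 10^{-3}$, since otherwise there is nothing to prove. Let $\cF=\Fb(x,y)$ be the function field of $\cC$, let $g$ be its genus, and let $H$ be the divisor of degree $d$ cut by the line at infinity. As usual, $L(D)$ is the Riemann-Roch space of a divisor $D$. For subspaces $A,B$ of a field, $AB$ denotes the span of the products.

We begin with two lemmas on dimensions. The first is a weak form of Castelnuovo's genus bound. To have it in every characteristic we derive it from the linear Kneser theorem \cite{HLX02}: if $A,B$ are nonzero subspaces of a finite separable field extension, and $E$ is the subfield $\{u\mid uAB\subseteq AB\}$, then $\dim AB\geq\dim A+\dim B-\dim E$.

\begin{lemma}\label{le:castelnuovo}
If $g\geq 1$ and $D\geq H$, then $\dim L(D)\leq 4(\deg D)^{2}/g$.
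\end{lemma}

\begin{proof}
After a general linear change of $x,y$ over $\Fb$, the pole divisor of $x$ is $H$ and $\cF/\Fb(x)$ is separable of degree $d$. Let $U$ be the $\Fb(x)$-span of $L(D)$ and let $\rho$ be its dimension over $\Fb(x)$.

Elements of $L(D-iH)$ that are independent modulo $L(D-(i+1)H)$ are independent over $\Fb(x)$, as one sees from the top power of $x$ in a relation with polynomial coefficients. Since $L(D-iH)=0$ for $id>\deg D$, we get $\dim L(D)\leq\rho\left(\frac{\deg D}{d}+1\right)\leq\frac{2\rho\deg D}{d}$.

We now take dimensions over $\Fb(x)$. If $U^{l+1}\neq\cF$, its stabilizer $E$ is a proper subfield containing $\Fb(x)$, so $y\notin E$. As $1,y\in U$, we have $\dim UE\geq 2\dim E$, and Kneser's theorem for $U^{l}$ and $UE$ gives $\dim U^{l+1}\geq\dim U^{l}+\rho/2$. Hence $U^{l}=\cF$ for some $l\leq 2d/\rho$, and $L(lD)$ contains a basis of $\cF$ over $\Fb(x)$.

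Multiplying this basis by $1,x,\ldots,x^{m}$ and using Riemann-Roch for large $m$, we find $d(m+1)\leq l\deg D+md+1-g$. Therefore $g\leq l\deg D\leq 2d\deg D/\rho$, and the lemma follows.
\end{proof}

The second lemma is the linear form of an inequality of Ruzsa. The proof is that of Petridis \cite{Pet12}, as adapted to fields by Lecouvey \cite{Lec14}.

\begin{lemma}\label{le:ruzsa}
For nonzero finite-dimensional $\Fb$-subspaces $A,B,C$ of $\cF$ we have $\dim A\cdot\dim BC\leq\dim AB\cdot\dim AC$.
\end{lemma}

\begin{proof}
Choose $0\neq X\subseteq A$ minimizing $\kappa=\dim XB/\dim X$. Fix a basis $c_{1},c_{2},\ldots$ of $C$, and put $C_{i}=\langle c_{1},\ldots,c_{i}\rangle$ and $X_{i}=\{u\in X\mid uc_{i}\in XC_{i-1}\}$. Since $X_{i}Bc_{i}\subseteq XBC_{i-1}$,
\begin{align*}
\dim XBC_{i}-\dim XBC_{i-1} & \leq\dim XB-\dim X_{i}B\leq\kappa(\dim X-\dim X_{i}) \\
 & =\kappa(\dim XC_{i}-\dim XC_{i-1}).
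\end{align*}
Summing over $i$, we get $\dim BC\leq\dim XBC\leq\kappa\dim XC\leq\frac{\dim AB}{\dim A}\dim AC$.
\end{proof}

Next we recall some facts from \cite{SV86}. Let $D^{(i)}$ be the Hasse derivatives with respect to a separating variable $x$, and let $\mathbf{m}$ be the vector of the monomials in $x,y$ of degree at most $1$, or at most $2$. The \textit{orders} of $\cC$ for lines, or for conics, are the integers $i$ such that $D^{(i)}\mathbf{m}$ is independent over $\cF$ of the previous derivatives. They are the possible multiplicities of intersection with a line, or a conic, at a general point of $\cC$; at any other nonsingular point the corresponding multiplicities are at least as large. If $i$ is an order and $p\nmid\binom{i}{i'}$, then $i'$ is an order. In particular, a positive order is either a power of $p$ or the sum of two smaller ones. Finally, if $\varepsilon\leq 2d$ is the largest order for conics, the St\"ohr-Voloch theorem bounds the number of nonsingular rational points by
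\begin{equation}\label{eq:sv}
\frac{4}{5}\varepsilon\max\{2g-2,0\}+\frac{2}{5}d(q+5).
\end{equation}

We can now produce the lacunary polynomial.

\begin{proposition}\label{pr:lacunary}
There are a power $Q=p^{j}$ with $\frac{1}{40\delta}\leq Q\leq 2\delta q$ and a nonzero polynomial $\Phi$ over $\Fb$ such that
\begin{equation*}
\Phi(x,y,x^{Q},y^{Q})=0\quad\text{in }\cF,
\end{equation*}
where $\Phi$ has degree $O(\delta Q)$ in its first two variables and $O(\delta q/Q)$ in its last two. Moreover, if some line meets $\cC$ with multiplicity exactly $2$ at a nonsingular point, then at a general point an irreducible conic meets $\cC$ with multiplicity $Q$.
\end{proposition}

\begin{proof}
There are at most $d^{2}/2$ singular points, so \eqref{eq:sv} gives $\varepsilon g\geq dq/40$. From $g\leq d^{2}/2$ and $\varepsilon\leq 2d$ we deduce $\varepsilon\geq\frac{1}{20\delta}\geq 50$ and $g\geq q/80\geq d$.

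Let $0,1,\kappa$ be the orders for lines. If $\kappa>2$, then $\kappa$ is a power of $p$ and the orders for conics are $0,1,2,\kappa,\kappa+1,2\kappa$; in this case we work with lines and set $Q=\kappa$, $M=2$. If $\kappa=2$, the orders for conics are $0,1,2,3,4,\varepsilon$, and $\varepsilon>8$ is a power of $p$; we work with conics and set $Q=\varepsilon$, $M=5$. This proves the last assertion, because for $\kappa=2$ a pair of lines has multiplicity at most $4$ at a general point. In both cases the orders are $0,1,\ldots,M-1,Q$, the bounds on $Q$ hold, and
\begin{equation}\label{eq:genus}
Qg\geq dq/80.
\end{equation}

Let $\mathbf{w}$ be the vector of signed maximal minors of the matrix with rows $D^{(i)}\mathbf{m}$, $i<M$. Replacing $x$ by a local parameter, or rescaling $\mathbf{m}$, acts on these rows by a triangular matrix. As for the usual Wronskian, it follows that the entries of $\mathbf{w}$ lie in $L\big(2MH+\binom{M}{2}\mathrm{div}(dx)\big)$, and this divisor has degree at most $10d+20g\leq 30g$.

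Rescale $\mathbf{w}$ so that one entry is $1$. Then all entries are $Q$-th powers, as in \cite{GV87}. Indeed, $\mathbf{w}\cdot D^{(i)}\mathbf{m}=0$ for all $i<Q$, and $D^{(s)}D^{(i)}=0$ when $s,i<Q\leq s+i$. So the Leibniz rule and induction on $s$ give $D^{(s)}\mathbf{w}\cdot D^{(i)}\mathbf{m}=0$ for $s,i<Q$. For $0<s<Q$ the vector $D^{(s)}\mathbf{w}$ is thus a multiple of $\mathbf{w}$, and it is zero because of the entry $1$. We have obtained a nontrivial relation
\begin{equation}\label{eq:relation}
\sum_{i+i'\leq 2}z_{ii'}^{Q}x^{i}y^{i'}=0,\qquad z_{ii'}\in L(Z),\quad Z\geq 0,\quad\deg Z\leq 30g/Q.
\end{equation}
A linear change of $x,y$ does not affect the statement. We may therefore suppose that, among the terms of top degree in \eqref{eq:relation}, the pure power of $y$ has a nonzero coefficient $z^{Q}$.

Set $a=\lceil 256d^{2}/g\rceil$ and $b=\lceil 30ag/(Qd)\rceil$, so that $a\deg Z\leq bd$. Let $\Phi$ be any polynomial of total degree at most $a$ in the first pair of variables and at most $b$ in the second. Division by \eqref{eq:relation} with respect to $y$ takes at most $a$ steps and never raises the total degree in $x,y$, so
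\begin{equation*}
z^{aQ}\Phi(x,y,x^{Q},y^{Q})=\sum_{i\leq a,\ i'\leq 1}u_{ii'}^{Q}x^{i}y^{i'},\qquad u_{ii'}\in L(aZ+bH).
\end{equation*}
By Lemma~\ref{le:castelnuovo}, the right-hand sides lie in a space of dimension at most
\begin{equation*}
2(a+1)\cdot\frac{4(2bd)^{2}}{g}\leq\frac{64ab^{2}d^{2}}{g}\leq\frac{a^{2}b^{2}}{4}<\binom{a+2}{2}\binom{b+2}{2}.
\end{equation*}
Hence some nonzero $\Phi$ gives zero. Finally, $a\ll d^{2}/g\ll\delta Q$ by \eqref{eq:genus}, and $b\ll d/Q=\delta q/Q$ because $Q\leq 2d$.
\end{proof}

When written in base $p$, the exponents occurring in $\Phi(x,y,x^{Q},y^{Q})$ have a long run of zero digits just below position $j$, and another just below position $e$. On rational points the Frobenius map rotates the digits. We are going to rotate these gaps and use Lemma~\ref{le:ruzsa} to impose many of them at once.

Let $S$ be the set of affine rational points of $\cC$, so that $dq/3\leq|S|\leq dq$. For $l\in\mathbb{Z}/e\mathbb{Z}$, consider the functions $x_{l}=x^{p^{l}}$ and $y_{l}=y^{p^{l}}$ on $\F_{q}^{2}$. For $J\subseteq\mathbb{Z}/e\mathbb{Z}$, let $V_{J}$ be the $\Fb$-span of the $p^{2|J|}$ independent functions $\prod_{l\in J}x_{l}^{u_{l}}y_{l}^{v_{l}}$ with $0\leq u_{l},v_{l}<p$, and define
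\begin{equation*}
\Delta(J)=p^{-2|J|}\dim(V_{J}|_{S}).
\end{equation*}
We have $\Delta(\emptyset)=1$. If $J\subseteq J'$ then $\Delta(J')\leq\Delta(J)$, because $V_{J'}=V_{J}V_{J'\setminus J}$. Also $\Delta(J+1)=\Delta(J)$, as we see by raising functions to the $p$-th power.

\begin{lemma}\label{le:gaps}
There is an absolute constant $c_{0}$ with the following property. For $n,w\geq 1$, let $J_{n}$ be the complement in $\mathbb{Z}/e\mathbb{Z}$ of the union of the intervals $[ij-w,ij)$, $0\leq i<n$. Then $\Delta(J_{n})\leq c_{0}^{n}\delta p^{w}$.
\end{lemma}

\begin{proof}
If $p^{w}<7$, then $\Delta(J_{n})\leq|S|p^{2nw}/q^{2}\leq 49^{n}\delta$. So we may suppose $p^{w}\geq 7$. Since $\Delta\leq 1$, we may also suppose that $\delta p^{w}$ is below a small absolute constant; in particular $w\leq\min\{j,e-j\}$.

For $J\subseteq J_{1}=[0,e-w)$, we read the elements of $V_{J}$ as polynomials of degree less than $N=q/p^{w}$ in each of $x,y$. As $2Nd<|S|$, B\'ezout's theorem shows that they vanish on $S$ only if they vanish on $\cC$. Thus $\dim(V_{J}|_{S})$ is the dimension of the image of $V_{J}$ in $\cF$.

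If the equation of $\cC$ has degrees $d_{1},d_{2}$ in $x,y$, its multiples in $V_{J_{1}}$ form a space of dimension $(N-d_{1})(N-d_{2})$. Since $d/2\leq\max\{d_{1},d_{2}\}\leq d$,
\begin{equation}\label{eq:onegap}
\tfrac{1}{2}\delta p^{w}\leq\Delta(J_{1})\leq 2\delta p^{w}.
\end{equation}
Next, $V_{J_{2}}$ consists of the polynomials of degree less than $Q/p^{w}$ in each of $x,y$ and less than $q/(Qp^{w})$ in each of $x^{Q},y^{Q}$. In each of the four variables, the degree of $\Phi$ is a fraction $O(\delta p^{w})$ of the allowed range. Counting the multiples of $\Phi$, we get
\begin{equation}\label{eq:twogaps}
\Delta(J_{2})\ll\delta p^{w}.
\end{equation}

Now let $I=J_{n}-(n-1)j$. Then $I\subseteq J_{1}$, and $I\cap J_{2}$ is a translate of $J_{n+1}$. Apply Lemma~\ref{le:ruzsa} with $A,B,C$ the images in $\cF$ of $V_{I\cap J_{2}}$, $V_{I\setminus J_{2}}$, $V_{J_{2}}$. The spaces $AB$ and $BC$ are the images of $V_{I}$ and $V_{I\cup J_{2}}$. By the description of $V_{J_{2}}$ above, $AC\subseteq CC$ lies in a sum of $2^{4}$ multiples of $C$. Therefore
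\begin{equation*}
\Delta(J_{n+1})\Delta(J_{1})\leq\Delta(I\cap J_{2})\Delta(I\cup J_{2})\leq 16\Delta(J_{n})\Delta(J_{2}).
\end{equation*}
By \eqref{eq:onegap} and \eqref{eq:twogaps} this gives $\Delta(J_{n+1})\ll\Delta(J_{n})$, and we conclude by induction.
\end{proof}

If the gaps cover all of $\mathbb{Z}/e\mathbb{Z}$, the lemma becomes a lower bound for $\delta$. The remaining case is handled by an argument modelled on the twisted Schwartz-Zippel lemma of \cite{BGT10}.

\begin{proof}[Proof of Thm.~\ref{th:curves}]
Note that $0<j<e$. With $w=\gcd(j,e)$ and $n=e/w$ we have $J_{n}=\emptyset$ and $p^{w}\leq r$, so Lemma~\ref{le:gaps} gives $\delta^{-1}\leq c_{0}^{e}r$. It remains to prove that
\begin{equation}\label{eq:goal}
\delta^{-1}\leq r\exp(O(n_{0})),\qquad\text{where }n_{0}=\lceil\sqrt{\log q}\rceil.
\end{equation}

By Dirichlet's theorem there are coprime integers $m,n$ with $1\leq n\leq n_{0}$ such that $\nu=nj-me$ satisfies $|\nu|<e/n_{0}$. In particular $p^{|\nu|}\leq\exp(n_{0})$. If $n=1$, then $p^{|\nu|}\geq\min\{Q,q/Q\}\gg\delta^{-1}$ and we are done, so let $n\geq 2$. Since $ij=im\frac{e}{n}+\frac{i\nu}{n}$, the points $ij$ with $0\leq i<n$ are distinct modulo $e$, and the distance $s_{i}$ from $ij$ to the next one in cyclic order satisfies $|s_{i}-\frac{e}{n}|\leq|\nu|$.

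If $n\mid e$, take $w=\frac{e}{n}+|\nu|$. Then $J_{n}=\emptyset$ and $p^{e/n}\leq r$, so $\delta^{-1}\leq c_{0}^{n}rp^{|\nu|}$, which proves \eqref{eq:goal}.

Suppose then that $n\nmid e$, so that $n\nmid\nu$. Replacing $j$ by $e-j$ only translates $J_{n}$, so we may assume $\nu>0$. Let $w$ be the largest integer with $c_{0}^{n}\delta p^{w}<1$; thus
\begin{equation}\label{eq:w}
\delta^{-1}\leq c_{0}^{n}p^{w+1}.
\end{equation}
If $p^{w}<7p^{3\nu}$ this implies \eqref{eq:goal}, so assume the opposite.

Take variables $\mathbf{X}_{i}=(X_{i},Y_{i})$ for $0\leq i<n$, to be evaluated at $(x_{ij},y_{ij})$. The polynomials of degree less than $p^{s_{i}}$ in each of $X_{i},Y_{i}$ form a space $W$ of dimension $q^{2}$, which represents every function on $\F_{q}^{2}$. We call \textit{relative degree} in $X_{i}$ or $Y_{i}$ the degree divided by $p^{s_{i}}$. Since $\Delta(J_{n})<1$, some nonzero $G\in W$ with all relative degrees at most $p^{-w}$ vanishes on $S$. As in the proof of Lemma~\ref{le:gaps}, $G$ gives zero in the field $\cF$; so does one of its irreducible factors, and we may take $G$ irreducible.

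Let $G^{\sigma}$ be obtained by raising the coefficients of $G$ to the power $p^{j}$. Raising the equation $G=0$ to the same power, we see that
\begin{equation*}
G^{*}=G^{\sigma}\big(\mathbf{X}_{1},\ldots,\mathbf{X}_{n-1},(X_{0}^{p^{\nu}},Y_{0}^{p^{\nu}})\big)
\end{equation*}
vanishes on $S$ too. Its relative degrees are at most $p^{3\nu-w}$.

We claim that $G$ and $G^{*}$ are coprime. The substitution above is a homeomorphism for the Zariski topology, so the zero set of $G^{*}$ is irreducible. If $G$ divided $G^{*}$, then $G^{*}$ would be a constant times $G^{s}$ for some integer $s$. Writing $D_{i}$ for the total degree of $G$ in $\mathbf{X}_{i}$, we would have $sD_{i+1}=D_{i}$ for $i<n-1$ and $sD_{0}=p^{\nu}D_{n-1}$. As $G$ is not constant, this means $s^{n}=p^{\nu}$, contradicting $n\nmid\nu$.

Let $\alpha_{v},\beta_{v}\leq\frac{1}{7}$ be the relative degrees of $G,G^{*}$ in the $2n$ variables $v$. The multiples of $G$ and the multiples of $G^{*}$ in $W$ vanish on $S$, and the two spaces intersect in the multiples of $GG^{*}$. Therefore
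\begin{equation*}
\frac{\delta}{3}\leq\frac{|S|}{q^{2}}\leq 1-\prod_{v}(1-\alpha_{v})-\prod_{v}(1-\beta_{v})+\prod_{v}(1-\alpha_{v}-\beta_{v})\leq\sum_{v}\alpha_{v}\sum_{v}\beta_{v};
\end{equation*}
for the last step, integrate the mixed derivative of $\prod_{v}(1-\xi\alpha_{v}-\eta\beta_{v})$ over $0\leq\xi,\eta\leq 1$. By \eqref{eq:w} we obtain $\delta\leq 12n^{2}p^{3\nu-2w}\leq 12n^{2}p^{5\nu}c_{0}^{2n}\delta^{2}$, and \eqref{eq:goal} follows.
\end{proof}

\section{Arcs in $\PG(2,q)$}

Let $K$ be an arc with $q+2-t$ points. Each of its points lies on $t$ \textit{tangents}, the lines containing no other point of $K$. For a point $a$, we write $a^{*}$ for the corresponding line of the dual plane.

We use Segre's envelope theorem \cite{Seg67} (see \cite[\S 10.1]{Hir98}). Let $\mu=1$ for $q$ even and $\mu=2$ for $q$ odd, and suppose that $t\geq 1$ and $|K|\geq\mu t+2$. Then there is a form $\varphi$ of degree $\mu t$ on the dual plane whose zeros on $a^{*}$, for each $a\in K$, are exactly the $t$ tangents at $a$, each with multiplicity $\mu$. For $q$ odd, at least one component of $\varphi$ is simple.

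\begin{lemma}\label{le:components}
Suppose that $1\leq t\leq 10^{-4}q$, and let $\cC$ be a component of $\varphi$ of degree $d$. Then $\cC$ is defined over $\F_{q}$ and has at least $0.45\,dq$ rational points. If $d=1$, then $\cC=b^{*}$ for a point $b\notin K$ such that $K\cup\{b\}$ is an arc. If $d=2$, then $q$ is odd and $K$ lies in a conic.
\end{lemma}

\begin{proof}
Each $a^{*}$ contains at least $d/\mu$ rational points of $\cC$, and these sets are disjoint for different $a\in K$. This gives $|K|d/\mu\geq 0.45\,dq>d^{2}$ rational points, so $\cC$ coincides with its Frobenius conjugate by B\'ezout's theorem.

If $\cC=b^{*}$, then $b$ lies on no secant of $K$, since secants are not zeros of $\varphi$. If $d=2$, then $\cC$ has $q+1$ rational points, which forces $\mu=2$, and all but at most $t-1$ of the lines $a^{*}$ are tangent to $\cC$. So more than $\frac{q+3}{2}$ points of $K$ lie on the dual conic. From a point outside a conic, its rational points are covered by at most $\frac{q+3}{2}$ lines, so no such point belongs to $K$.
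\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:arcs}\eqref{th:arcsplane}]
We may suppose that $K$ is complete and $1\leq t\leq\tau(q)$. A component of $\varphi$ has degree at most $2\tau(q)$, hence at most $2$ by Theorem~\ref{th:curves}. By Lemma~\ref{le:components}, $q$ is odd and $K$ lies in a conic.
\end{proof}

We turn to $q=r^{2}$. A bar will denote the $r$-th power of the coordinates. The map $(u,v)\mapsto(\bar{v},\bar{u})$ is the Frobenius map of an $\F_{r}$-structure on $\mathbb{P}^{2}\times\mathbb{P}^{2}$, and we call \textit{real} whatever is defined over $\F_{r}$ for this structure. The real points are the pairs $(a,\bar{a})$ with $a\in\PG(2,q)$.

A variety or a map is \textit{bounded} if it is given by equations of degree $O(1)$. Images, components, fibres, singular loci and the like of bounded objects are bounded. By \cite{LW54}, a bounded irreducible variety of dimension $m$ has $r^{m}+O(r^{m-1/2})$ real points if it is real, and $O(r^{m-1})$ if it is not. We also use Bertini's theorem \cite[Thm. 6.3]{Jou83}: in any characteristic, the preimage of a general line under a dominant morphism from an irreducible variety to $\mathbb{P}^{2}$ is irreducible.

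\begin{proof}[Proof of Thm.~\ref{th:square}]
For $q$ non-square we have $r\leq q^{1/3}$, and Theorem~\ref{th:arcs}\eqref{th:arcsplane} gives the strict inequality. For $q$ square the lower bound comes from the known examples, and for $q$ even the upper bound is Segre's. So let $q=r^{2}$ be odd and large, and suppose that $K$ is a complete arc, not a conic, with $t\leq r$. We will find a point of $K$ with $r+1$ tangents.

Let $\cC$ be a simple component of $\varphi$. By Lemma~\ref{le:components}, its degree satisfies $3\leq d\leq 2r$ and Proposition~\ref{pr:lacunary} applies. The bounds on $Q$ show that both $d$ and $Q$ are within a constant factor of $r$. Hence $\Phi$ has bounded degree, and it yields a relation of bounded degree among $x,y,x^{r},y^{r}$ (if $Q<r$, raise it to the power $r/Q$). Taking an irreducible factor and homogenizing, we get a bounded irreducible hypersurface $Y=\{\Psi(u,v)=0\}$ that contains $(P,\bar{P})$ for every point $P$ of $\cC$ over $\Fb$. It has $\gg r^{3}$ real points, so it is real.

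We first place most of $K$ on a surface. Neither gradient $\partial_{u}\Psi$, $\partial_{v}\Psi$ is zero: otherwise both would be, as $Y$ is real, and $\Psi$ would be a $p$-th power. So $\gamma=(\partial_{u}\Psi,\partial_{v}\Psi)$ is a real rational map from $Y$ to the product of two copies of the original plane. Let $X$ be the closure of its image, and let $\pi_{1},\pi_{2}$ be the two projections of $X$.

Only $O(q)$ points of $\cC$ are singular points of $\varphi=0$, and $\gamma$ is undefined at only $O(q)$ real points of $Y$. At any other point $P\in\cC\cap a^{*}$ with $a\in K$, the line $a^{*}$ meets $\cC$ with multiplicity exactly $2$. Differentiating $\Psi(P,\bar{P})=0$ along $\cC$ shows that $\partial_{u}\Psi$ is the tangent line, so $\gamma(P,\bar{P})=(a,\bar{a})$. Thus $\gamma$ sends $\gg r^{3}$ real points to at most $|K|$ points, and $\dim X\leq 2$. Since each $a^{*}$ contains $\gg r$ points of $\cC$, we also have $(a,\bar{a})\in X$ for all but $O(r)$ points $a\in K$. It follows that $X$ is a real surface, and all but $O(r^{3/2})$ of its real points come from $K$.

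Next we compute the degree of $X$. For a general $P\in\cC$, the form $\Psi(\cdot,\bar{P})$ vanishes on $\cC$ to order at least $r$ at $P$. It therefore vanishes to order at least $\min\{r,Q\}$ on the conic given by Proposition~\ref{pr:lacunary}, and by B\'ezout's theorem it vanishes on the whole conic. The set of those $v$ for which $\Psi(\cdot,v)$ vanishes on an irreducible conic $Z_{v}$ is constructible and bounded. It contains almost all points of an irreducible curve of degree $d\gg r$, so it is dense.

For general $v$, the map $\pi_{1}\gamma$ sends $Z_{v}\times\{v\}$ birationally to the dual conic of $Z_{v}$, as $p$ is odd; by Euler's identity, $\pi_{2}\gamma$ sends it into the line $v^{*}$. If $\pi_{1}(X)$ were a curve, $Z_{v}$ would not depend on $v$, and neither would $\Psi$. So $\pi_{1}$ is dominant, and by symmetry $\pi_{2}$ is too. By Bertini's theorem $\pi_{2}^{-1}(v^{*})$ is irreducible, so it is the closure of $\gamma(Z_{v}\times\{v\})$, and $\pi_{1}$ maps it birationally to a conic. It is also generically reduced, since $d\pi_{2}=0$ would imply $d\pi_{1}=0$ by symmetry, which is absurd.

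If $H_{1},H_{2}$ are the pullbacks to $X$ of the class of a line, we have shown that
\begin{equation}\label{eq:degree}
H_{1}\cdot H_{2}=2.
\end{equation}
The Hodge index theorem gives $H_{1}^{2}=H_{2}^{2}\leq 2$, so $\pi_{1}$ is separable.

Only $O(r)$ rational lines $\ell$ make $X\cap(\ell\times\bar{\ell})$ infinite. Indeed, the curves contracted by $\pi_{1}$ or $\pi_{2}$ are $O(1)$ in number, and each accounts for at most one $\ell$. If some other curve of $X$ lies in a product of lines $\ell\times\ell'$, then $\ell'$ is not general in the sense above, and it determines $\ell$ up to finitely many choices. Such pairs $(\ell,\ell')$ therefore lie in a bounded variety of dimension at most $1$.

For $b\in K$, let $\rho_{b}:X\dashrightarrow\mathbb{P}^{1}\times\mathbb{P}^{1}$ be the projection from $b$ in the first factor and from $\bar{b}$ in the second. It is injective on the points coming from $K\setminus\{b\}$, so it is dominant. By \eqref{eq:degree} it has degree at most $2$, and in particular it is separable. If its degree were $2$, the corresponding real involution would pair all but $O(r)$ real points of $X$, and some pair would consist of two points of $K\setminus\{b\}$ collinear with $b$. Hence $\rho_{b}$ is birational. On the other hand, if $(b,\bar{b})\notin X$ and $\pi_{1}^{-1}(b)$ is finite, the two pencils defining $\rho_{b}$ have no fixed curve and no common base point, and \eqref{eq:degree} shows that the degree is $2$. Therefore only $O(1)$ points $b\in K$ have $(b,\bar{b})\notin X$.

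Discarding $O(r)$ points, we can now choose $a\in K$ such that:
\begin{enumerate}[(i)]
\item $(a,\bar{a})$ is a nonsingular point of $X$ at which $\pi_{1}$ is \'etale;
\item $X\cap(\ell\times\bar{\ell})$ is finite for every rational line $\ell$ through $a$;
\item $\rho_{b}$ is \'etale at $(a,\bar{a})$ for every $b\in K$ with $(b,\bar{b})\notin X$.
\end{enumerate}
The real tangent vectors of $X$ at $(a,\bar{a})$ have the form $(\xi,\bar{\xi})$, with $\xi$ in a two-dimensional $\F_{r}$-space. By (i) this space spans the tangent plane at $a$, so it determines $r+1$ distinct rational lines $\ell$ through $a$. For each of them, $\ell\times\bar{\ell}$ meets $X$ non-transversally at $(a,\bar{a})$. By (ii) and \eqref{eq:degree} it meets $X$ nowhere else, and by (iii) $\ell$ contains no $b\in K$ with $(b,\bar{b})\notin X$. All these lines are thus tangents of $K$, contradicting $t\leq r$.
\end{proof}

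\section{Arcs in $\PG(k-1,q)$}

It remains to prove Theorem~\ref{th:arcs}\eqref{th:arcsmds}. For $q$ odd this is a standard projection argument. For $q$ even we must first understand arcs in $\PG(3,q)$; we follow the route of \cite{BTB88} and \cite{ST93}, with Theorem~\ref{th:curves} as the bound for plane sections.

We need two known facts for $q>4$ even. First, an arc in $\PG(3,q)$ has at most $q+1$ points \cite{Cas69}. One with $q+1$ points is projectively equivalent to
\begin{equation}\label{eq:cg}
\{(1,x,x^{2^{s}},x^{2^{s}+1})\mid x\in\F_{q}\}\cup\{(0,0,0,1)\},\qquad\gcd(s,e)=1,
\end{equation}
on which $\mathrm{PGL}_{2}(\F_{q})$ acts transitively \cite{CG82}. Second, if $K$ is an arc in $\PG(3,q)$ with $q+3-t\geq t+3$ points, there is a form $\varphi$ of degree $t$ on the dual space with the following property \cite{BTB88} (see also \cite{BL19}): for distinct $a,b\in K$, its zeros on the line $a^{*}\cap b^{*}$ are exactly the $t$ planes that meet $K$ only in $a$ and $b$.

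\begin{lemma}\label{le:space}
Let $q$ be even. Every arc $K$ in $\PG(3,q)$ with at least $q+3-\tau(q)$ points lies in an arc with $q+1$ points.
\end{lemma}

\begin{proof}
We may suppose that $K$ is complete and $2\leq t\leq\tau(q)$. Let $\Sigma$ be a component of $\varphi$, of degree $d$. The lines $a^{*}\cap b^{*}$ provide $\binom{|K|}{2}d\geq 0.49\,dq^{2}$ rational points of $\Sigma$, all nonsingular on $\varphi=0$. In particular $\Sigma$ is defined over $\F_{q}$. It is not a plane, since the corresponding point could be added to $K$.

Suppose that $d\geq 3$. Take one of these points $P$ as the origin of rational affine coordinates with tangent plane $z=0$, so that locally $\Sigma$ is $z=f(x,y)$ for a power series $f$ of order at least $2$. The plane $y=ux+vz$ cuts a branch $z=\zeta(x)=\sum_{i\geq 2}\zeta_{i}(u,v)x^{i}$, and by induction $\zeta_{i}$ is a polynomial of degree at most $2i-2$. Form the matrix of the coefficients of $1,x,\zeta,x^{2},x\zeta,\zeta^{2}$ up to $x^{2d}$. Its $6\times 6$ minors have degree at most $24d$ in $u,v$, and they all vanish if the branch lies on a line or a conic.

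For general $u,v\in\Fb$ the section is irreducible, by Bertini's theorem applied to the projection from $P$, and it is nonsingular at $P$. A conic then meets it with multiplicity at most $2d$, so some minor is a nonzero polynomial. Hence, for at least $q^{2}-24dq$ rational planes through $P$, the unique component of the section through $P$ has degree at least $3$; by uniqueness it is rational. Averaging over all rational planes, we find a section whose rational components of degree at least $3$ contain together at least $0.45\,dq$ rational points. One of them contradicts Theorem~\ref{th:curves}.

So all components of $\varphi$ are quadrics. The restriction of $\varphi$ to a plane $a^{*}$ is the envelope of the projection of $K$ from $a$. By Theorem~\ref{th:curves} and Lemma~\ref{le:components}, it consists of $t$ distinct rational lines, dual to points that extend the projected arc. No three of these lines are concurrent: each of the points lies on a hyperoval containing the projected arc, and two hyperovals sharing more than half of their points coincide. A component $\Sigma$ cannot be a cone, as its vertex would lie on every $a^{*}$. So $\Sigma$ is nonsingular and tangent to every $a^{*}$, and $K$ lies on the dual quadric $\Sigma^{*}$.

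If there were two components $\Sigma_{1},\Sigma_{2}$, each $a^{*}$ would contain four rational points of $\Sigma_{1}\cap\Sigma_{2}$. These are singular on $\varphi=0$, so they lie on no other $b^{*}$. A component of the quartic $\Sigma_{1}\cap\Sigma_{2}$ has at most $q+1+2\sqrt{q}$ rational points, so the presence of $4|K|$ of them forces it to consist of four lines. Then $\Sigma_{1}^{*}\cap\Sigma_{2}^{*}$ consists of the four dual lines and $|K|\leq 8$, which is false. Hence $t=2$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:arcs}\eqref{th:arcsmds}]
Suppose that $K$ is an arc with $q+2$ points in $\PG(k-1,q)$. We claim that its projection from any $k-3$ of its points lies in a conic. For $q$ odd this is Theorem~\ref{th:arcs}\eqref{th:arcsplane}.

For $q$ even we have $k\geq 5$. Project first from $k-5$ of the chosen points to get an arc $K'$ in $\PG(4,q)$, and let $a,b$ be the last two. We view linear forms as functions on a set of vectors representing $K'\setminus\{a,b\}$, and we let $W$ be the space of forms vanishing at both $a$ and $b$. Write $x_{l}=x^{2^{l}}$, with indices modulo $e$.

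By Lemma~\ref{le:space} and \eqref{eq:cg}, we can scale and parametrize the vectors so that $W=\langle 1,x_{0},x_{s}\rangle$ and the forms vanishing at $a$ are $W+\langle x_{0}x_{s}\rangle$; here $x$ takes $q+5-k$ values. In the same way, $W$ has a basis $E,A,B$ such that $B/E=(A/E)^{2^{u}}$ for some $u$ coprime to $e$, and the forms vanishing at $b$ are $W+\langle AB/E\rangle$.

The function $A^{2^{u}}E-E^{2^{u}}B$ has degree at most $2$ over $\F_{2}$ and vanishes on more than three quarters of $\F_{q}$, so it vanishes identically. This is a linear relation among the nine products of one of $1,x_{u},x_{s+u}$ with one of $1,x_{0},x_{s}$, and its matrix of coefficients has rank $2$. If $u\neq\pm s$, the nine products are distinct reduced monomials, which is impossible. Exchanging $A$ and $B$ if necessary, we may thus assume $u=s$.

If $s\neq\pm 1$, the only coincidence among the products is $1\cdot x_{s}=x_{s}\cdot 1$. The row and column spaces of the matrix then give $\langle A,E\rangle=\langle 1,x_{0}\rangle$ and $\langle E,B\rangle=\langle 1,x_{s}\rangle$. So $E$ is constant and $AB/E\in W+\langle x_{0}x_{s}\rangle$. As $K'\setminus\{a,b\}$ spans the space, every form vanishing at $b$ vanishes at $a$, which is absurd. Hence $s=\pm 1$, the points $(1,x_{0},x_{s})$ lie on a conic, and the claim is proved.

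Finally, take $k$ points of $K$ as the coordinate points. The other points $(u_{1},\ldots,u_{k})$ have all coordinates nonzero, and by the claim any three of the functions $u_{i}^{-1}$ are linearly dependent on them. The $q+2-k$ points $(u_{1}^{-1},\ldots,u_{k}^{-1})$ therefore lie on a rational line. The coordinate hyperplanes cut this line in $k$ further points, and these are distinct: otherwise some ratio $u_{i}/u_{i'}$ would be constant, and $q$ points of $K$ would lie in a hyperplane. We have found $q+2$ rational points on a line, a contradiction.
\end{proof}

\end{document}
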